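# A short proof of parallel repetition for multiplayer XOR games, with an extension to all games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Braverman and Minzer proved that the value of a $k$-player XOR game, if less than 1, decays exponentially under parallel repetition. We give a one-page elementary proof. It is an induction over pairs of question tuples, and each step uses one Cauchy–Schwarz inequality and the fact that solutions of a linear equation are closed under $x-y+z$. The proof works over every Abelian group and gives an explicit rate that depends only on the question distribution. A separate, non-quantitative argument extends exponential decay to all finite multiplayer games.

## 1. Introduction

A *$k$-player game* $G$ consists of:

- a finite set $\Omega$ with a probability distribution $\mu$ of full support;
- question maps $q_1,\dots,q_k$ defined on $\Omega$;
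- an answer set $A$ and, for each $\omega\in\Omega$, a possibly empty set $D_\omega\subseteq A^k$.

The verifier draws $\omega\sim\mu$, sends $q_i(\omega)$ to player $i$, and accepts if the tuple of answers lies in $D_\omega$. The value $\operatorname{val}(G)$ is the largest acceptance probability that non-communicating players can achieve.

In the repeated game $G^n$, the verifier draws $x\sim\mu^n$ and sends $q_i(x)=(q_i(x_1),\dots,q_i(x_n))$ to player $i$. Each player returns $n$ answers, and all $n$ coordinates must be won. Throughout, maps act on strings coordinatewise.

Call $G$ *affine* if $A$ is an Abelian group and every $D_\omega$ is closed under $(d,d',d'')\mapsto d-d'+d''$. Every XOR game is affine: $\Omega$ is the support of the question distribution, $q_i$ is the $i$-th coordinate, and
$$D_\omega=\{d\in A^k: d_1+\dots+d_k=t(\omega)\}.$$

### Previous results

For two-player games of value less than 1, Raz [12] proved exponential decay of $\operatorname{val}(G^n)$, and Rao [11] proved a concentration bound. For general multiplayer games, exponential decay is the parallel repetition conjecture, which goes back to [7]. The best general result, due to Verbitsky [14], is that $\operatorname{val}(G^n)\to0$.

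Exponential decay was proved for connected games by Dinur, Harsha, Venkat and Yuen [6], and for the GHZ game by Braverman, Khot and Minzer [3]. Bhangale, Braverman, Khot, Liu and Minzer [2] proved it for 3-player XOR games whose question distribution has no embedding into $\mathbb Z$. For arbitrary predicates on the GHZ support, Liu, Lovett and Mittal [10] obtained the bound $\exp(-n^c)$.

Braverman and Minzer [4, Theorem 1.3] proved exponential decay for all $k$-player XOR games over $\mathbb F_p$, and noted that their proof extends to finite Abelian groups. To our knowledge, theirs is the only previous proof. It has four stages:

1. Transform the game using a linearity test.
2. Show that the new game has no perfect commuting-operator strategy.
3. Deduce a contradiction that is witnessed by cancellation in free groups.
4. Convert this cancellation into Cauchy–Schwarz steps that bound the Fourier expansion of the winning probability.

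### What is new

Our main contribution is a short proof of their theorem, in a stronger form.

**Theorem 1.** *Let $G$ be an affine game with $\operatorname{val}(G)<1$, for example an XOR game with any number of players over any Abelian group. Put $N=|\Omega|$ and $\mu_{\min}=\min_\omega\mu(\omega)$. Then for all $n$,*
$$\operatorname{val}(G^n)\le\Bigl(1-\mu_{\min}\,4^{-\binom N2}\Bigr)^n .$$

**Section 2 is the entire proof, and it uses no outside result.** It needs no linearity test, operators, free groups or Fourier analysis. Its sequence of Cauchy–Schwarz steps is fixed in advance, independently of the predicate. This is why the rate does not depend on $k$, $A$ or $t$.

Section 3 is a supplement and is not needed for Theorem 1. It removes the assumption on the predicate, but gives no explicit rate.

**Theorem 2.** *For every game $G$ with a finite answer set and every $\delta>0$, there is $c>0$ such that, for all $n$, every strategy for $G^n$ wins at least $(\operatorname{val}(G)+\delta)n$ coordinates with probability at most $e^{-cn}$.*

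Taking $\delta=1-\operatorname{val}(G)$ gives the parallel repetition conjecture. In contrast with Theorem 1, the rate for general games cannot depend on the question distribution alone [9].

**Sources of ideas.** Doubling a game by conditionally independent sampling appears in [9] and [4]. Our map $\rho$ below was suggested by the re-indexing of challenges in [4, Lemma 3.3]. Splitting a distribution into a mixture and fixing the unwanted coordinates is standard; see [8]. Merging two letters goes back to Shelah's proof of the Hales–Jewett theorem [13]. The operation $x-y+z$ is the Mal'tsev operation familiar from constraint satisfaction [5]. Section 3 also uses Raz's relative entropy estimate [12], a de Finetti-type exchangeability argument, and a limit modelled on Austin's sated extensions [1].

## 2. Proof of Theorem 1

Write $\Omega=\{1,\dots,N\}$ with $\mu(1)\le\dots\le\mu(N)$. List the pairs of elements by their larger element, and then by their smaller one:
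$$\{1,2\},\ \{1,3\},\ \{2,3\},\ \{1,4\},\ \{2,4\},\ \{3,4\},\ \dots$$

Call a game on $(\Omega,\mu)$ *$m$-solvable* if one can choose $d(\omega)\in D_\omega$ for every $\omega$ so that each of the first $m$ pairs $\{\omega,\omega'\}$ satisfies
$$q_i(\omega)=q_i(\omega')\ \Longrightarrow\ d_i(\omega)=d_i(\omega')\qquad\text{for every player } i. \tag{1}$$
If (1) holds for all pairs, then $d$ is a perfect strategy. So a game of value less than 1 is not $\binom N2$-solvable.

**The doubled game.** For $a<b$, let $\rho:\Omega\to\Omega$ send $a$ to $b$ and fix everything else. Define a game $G_{ab}$ on the same $(\Omega,\mu)$ with twice as many players. Player $i$ receives $q_i(\omega)$ and answers $d_i$. Player $i'$ receives $q_i(\rho(\omega))$ and answers $e_i$. The verifier accepts if
$$d\in D_\omega,\qquad e\in D_{\rho(\omega)},\qquad d_i=e_i\ \text{ for every $i$ with } q_i(a)=q_i(b). \tag{2}$$
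If $G$ is affine, so is $G_{ab}$.

**Lemma 3.** *Let $0\le\varepsilon\le1$. If $\operatorname{val}(G_{ab}^n)\le(1-\varepsilon)^n$ for all $n$, then $\operatorname{val}(G^n)\le(1-\varepsilon/4)^n$ for all $n$.*

*Proof.* Let $(f_i)$ be a strategy for $G^n$, and let $W\subseteq\Omega^n$ be the set on which it wins. Draw $x\sim\mu^n$. Independently draw $r\in\{a,b\}^n$, with independent entries distributed as $\mu$ conditioned on $\{a,b\}$. Put
$$y_j=\begin{cases}r_j&\text{if }x_j\in\{a,b\},\\ x_j&\text{otherwise.}\end{cases}$$
Let $\bar x$ be $x$ with the letters $a$ and $b$ merged. Given $\bar x$, the strings $x$ and $y$ are independent and identically distributed. By Cauchy–Schwarz,
$$\Pr[x\in W]^2\le \mathbb E\bigl[\Pr[x\in W\mid\bar x]^2\bigr]=\Pr[x,y\in W].$$

Now fix $r$, let $T=\{j:r_j=b\}$, and fix $x_j$ for all $j\notin T$. Outside $T$, both $x$ and $y$ are now fixed. On $T$, the entries $x_j$ are still independent with law $\mu$, and $y_j=\rho(x_j)$.

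Consider $G_{ab}$ repeated over the coordinates in $T$. Player $i$ knows $q_i(x)$ and player $i'$ knows $q_i(y)$. Let them answer $f_i(q_i(x))$ and $f_i(q_i(y))$, restricted to $T$. If $x,y\in W$, the first two conditions of (2) hold in every coordinate. The third always holds, because $q_i(a)=q_i(b)$ implies $q_i(x)=q_i(y)$. Hence the conditional probability that $x,y\in W$ is at most $(1-\varepsilon)^{|T|}$.

Each $j$ lies in $T$ independently with probability $\mu(b)/(\mu(a)+\mu(b))\ge\frac12$. Therefore
$$\Pr[x\in W]^2\le\mathbb E\,(1-\varepsilon)^{|T|}\le(1-\varepsilon/2)^n\le(1-\varepsilon/4)^{2n}.\qquad\square$$

**Lemma 4.** *Let $G$ be affine, and let $\{a,b\}$, with $a<b$, be pair number $m+1$. If $G_{ab}$ is $m$-solvable, then $G$ is $(m+1)$-solvable.*

*Proof.* Let $(d(\omega),e(\omega))_{\omega\in\Omega}$ witness that $G_{ab}$ is $m$-solvable. Keep $d(\omega)$ for $\omega\ne b$, and replace $d(b)$ by
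$$d^*=d(b)-e(b)+e(a).$$
All three terms lie in $D_b$, since $\rho(a)=\rho(b)=b$. So $d^*\in D_b$. We need to check (1) only for those of the first $m+1$ pairs that contain $b$.

- *The pair $\{a,b\}$.* Suppose $q_i(a)=q_i(b)$. By (2), $d_i(b)=e_i(b)$ and $d_i(a)=e_i(a)$. Hence $d_i^*=d_i(a)$.
- *A pair $\{c,b\}$ with $c<a$.* Suppose $q_i(c)=q_i(b)$. Then player $i'$ receives the same question at $a$, $b$ and $c$. Both $\{c,a\}$ and $\{c,b\}$ are among the first $m$ pairs, so $e_i(a)=e_i(c)=e_i(b)$. Hence $d_i^*=d_i(b)=d_i(c)$. $\square$

**Proof of Theorem 1.** We show by induction on $m$ that every affine game $G$ on $(\Omega,\mu)$ that is not $m$-solvable, whatever its number of players, satisfies
$$\operatorname{val}(G^n)\le(1-\mu_{\min}4^{-m})^n\qquad\text{for all }n.$$

If $G$ is not $0$-solvable, then some $D_\omega$ is empty. The players lose whenever $\omega$ occurs, which gives the bound for $m=0$.

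If $G$ is not $(m+1)$-solvable, then by Lemma 4 the affine game $G_{ab}$ is not $m$-solvable. Apply the induction hypothesis to $G_{ab}$, and then Lemma 3.

The case $m=\binom N2$ is the theorem. $\blacksquare$

**Remark.** The only properties of $\phi(x,y,z)=x-y+z$ that we used are $\phi(x,x,z)=z$ and $\phi(x,y,y)=x$. So Theorem 1 holds whenever all the sets $D_\omega$ are closed under one such operation on $A$, applied coordinatewise. For example, the $D_\omega$ may be cosets of subgroups of $A^k$ for a non-Abelian group $A$, with $\phi(x,y,z)=xy^{-1}z$.

## 3. Supplement: proof of Theorem 2

We again make the answers at different points of $\Omega$ consistent, step by step. Without linear structure we cannot repair individual answers, so we couple distributions of answers instead.

We use three standard facts about the relative entropy $\mathrm{KL}$: the chain rule, Pinsker's inequality, and superadditivity. The last says that $\mathrm{KL}(\nu\,\|\,\prod_j\lambda_j)\ge\sum_j\mathrm{KL}(\nu^{(j)}\|\lambda_j)$, where the $\nu^{(j)}$ are the marginals of $\nu$.

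Suppose that the theorem fails for some $\delta$ and some game on $(\Omega_0,\mu_0)$ of value $v$. Each coordinate is won with probability at most $v$. By Markov's inequality, the probability in the theorem is therefore at most $v/(v+\delta)<1$ for every $n$. So failure gives, for infinitely many $n$, a strategy that wins at least $(v+\delta)n$ coordinates on a set $W_n\subseteq\Omega_0^n$ of measure $e^{-o(n)}$.

From now on $n$ ranges over these values, and $\lim_n$ is taken along a fixed non-principal ultrafilter on them. Relabel the questions so that the $q_i$ have disjoint ranges in one finite set $\Sigma$. Each strategy can then be written as a single function $f_n:\Sigma^n\to A^n$.

### 3.1 Sources and tables

A *source* is a finite set $\Omega$ with a full-support distribution $\mu$ and distributions $\nu_n$ on $\Omega^n$ such that
$$\mathrm{KL}(\nu_n\|\mu^n)=o(n).$$
In particular, $\Omega_0$ is a source when $\nu_n$ is $\mu_0^n$ conditioned on $W_n$. A *morphism* $\pi:\Omega'\to\Omega$ is a map that pushes $\mu'$ to $\mu$ and each $\nu'_n$ to $\nu_n$. Sources are closed under two constructions.

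- **Quotients.** Push both distributions forward along a surjection. By the chain rule, relative entropy does not increase.
- **Fibre products.** Given finitely many morphisms $\Omega_m\to\Omega$, take the set of all tuples in $\prod_m\Omega_m$ whose entries have a common image. For both $\mu$ and $\nu_n$, draw the image first, and then draw its lifts to the factors conditionally independently. The new $\mu$ has full support, and the projections are morphisms. By the chain rule, the relative entropy is at most the sum of those of the factors.

A *table* on $\Omega$ is a function $y:\Sigma^\Omega\to A$. It assigns an answer to every possible question map $u:\Omega\to\Sigma$. For $x\in\Omega^n$ and $j\in[n]$, the strategy defines the table
$$Y_j(x):\ u\mapsto f_n(u(x))_j .$$
A morphism $\pi:\Omega'\to\Omega$ sends a table $y$ on $\Omega'$ to the table $(\pi y)(u)=y(u\circ\pi)$ on $\Omega$. It thus also acts on tuples of tables and on their distributions. Note that $\pi Y_j(x)=Y_j(\pi x)$.

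Tables $y_1,\dots,y_t$ are *consistent at* $\omega_1,\dots,\omega_t$ if
$$u(\omega_l)=u(\omega_m)\ \Longrightarrow\ y_l(u)=y_m(u)\qquad\text{for all } u,l,m.$$
Morphisms preserve consistency.

### 3.2 The distribution at one point

For a point $\omega$ of a source $\Omega$, define a measure $p(\omega)$ on tables by
$$p(\omega)(y)=\frac1{\mu(\omega)}\lim_n\Pr[\,Y_J(X)=y,\ X_J=\omega\,], \tag{3}$$
where $X\sim\nu_n$ and $J\in[n]$ is uniform and independent of $X$.

**Lemma 5.** *Each $p(\omega)$ is a probability distribution, and $\pi\,p(\omega')=p(\pi\omega')$ for every morphism $\pi:\Omega'\to\Omega$.*

*Proof.* Let $X'\sim\nu'_n$ and $X=\pi X'$. Conditioning $(\mu')^n$ on its image under $\pi$ gives a product measure. So the chain rule and superadditivity give
$$\sum_{j=1}^n\mathbb E_X\,\mathrm{KL}\Bigl(\operatorname{law}(X'_j\mid X)\ \Big\|\ \mu'\bigl(\cdot\mid\pi^{-1}(X_j)\bigr)\Bigr)\le\mathrm{KL}\bigl(\nu'_n\,\|\,(\mu')^n\bigr)=o(n).$$
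By Pinsker's inequality, the law of $X'_J$ given $(X,J)$ is at expected total variation distance $o(1)$ from $\mu'(\cdot\mid\pi^{-1}(X_J))$. Hence, with $\omega=\pi\omega'$,
$$\Pr[Y_J(X)=y,\ X'_J=\omega']=\frac{\mu'(\omega')}{\mu(\omega)}\Pr[Y_J(X)=y,\ X_J=\omega]+o(1).$$
This gives $\pi\,p(\omega')=p(\omega)$. Applying it to the quotient onto a single point shows that $p(\omega')$ has total mass 1. $\square$

### 3.3 Coupling the distributions

**Proposition 6.** *One can assign to every tuple $\omega_1,\dots,\omega_t$ of points of every source a distribution $p(\omega_1,\dots,\omega_t)$ on tuples of tables consistent at these points, agreeing with (3) for $t=1$, such that:*

*(a) $\pi\,p(\omega_1,\dots,\omega_t)=p(\pi\omega_1,\dots,\pi\omega_t)$ for every morphism $\pi$;*

*(b) for $t\ge1$, the first $t-1$ tables have law $p(\omega_1,\dots,\omega_{t-1})$, and the last has law $p(\omega_t)$.*

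*Proof.* We induct on the length, for all sources at once. Length 0 is trivial, and length 1 is Lemma 5. Suppose that $p$ is defined up to length $t+1$.

Call $H=(\Omega,\boldsymbol\omega,a,b)$, with $\boldsymbol\omega\in\Omega^t$ and $a,b\in\Omega$, a *marked source*. We must define $p(\boldsymbol\omega,a,b)$. Put
$$U=\{u\in\Sigma^\Omega:u(a)=u(b)\}.$$
Write a tuple of $t+1$ tables as $(s,y)$, where $y$ is the last table, and let $Z=(s,y|_U)$.

**Step 1: $Z$ has the same law under $p(\boldsymbol\omega,a)$ and under $p(\boldsymbol\omega,b)$.**

Let $\Omega^*$ be the fibre product of $2M$ copies of $\Omega$ over the quotient that merges $a$ and $b$. Call its projections $\pi_1,\dots,\pi_{2M}$. It contains the diagonal points $\omega_l^*=(\omega_l,\dots,\omega_l)$. It also contains the point $c=(a,\dots,a,b,\dots,b)$, with $M$ entries of each kind.

Draw $(s^*,y^*)\sim p(\boldsymbol\omega^*,c)$ and put $(s^m,y^m)=\pi_m(s^*,y^*)$. Three facts hold.

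- By (a), $(s^m,y^m)$ has law $p(\boldsymbol\omega,a)$ for $m\le M$, and law $p(\boldsymbol\omega,b)$ for $m>M$.
- For $u\in U$, the map $u\circ\pi_m$ does not depend on $m$. So neither does $y^m|_U$.
- The sequence $s^1,\dots,s^{2M}$ is exchangeable. Indeed, $s^*\sim p(\boldsymbol\omega^*)$ by (b). Permutations of the copies are morphisms that fix $\boldsymbol\omega^*$, so by (a) they preserve this law.

Fix a value $(s,z)$ of $Z$. Put $\xi_m=\mathbf 1[s^m=s]$ and
$$\Delta=\frac1M\Bigl(\sum_{m\le M}\xi_m-\sum_{m>M}\xi_m\Bigr).$$
By the first two facts, the probabilities of $(s,z)$ under the two laws differ by $\mathbb E\bigl[\Delta\cdot\mathbf 1[y^1|_U=z]\bigr]$. By the third,
$$\mathbb E\Delta^2=\frac2M\bigl(\mathbb E\xi_1^2-\mathbb E\xi_1\xi_2\bigr)\le\frac2M .$$
So the difference is at most $\sqrt{2/M}$ in absolute value. Since $M$ is arbitrary, it is zero.

**Step 2: a consistent coupling.**

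Draw $Z$ from its common law. Given $Z$, complete it independently to $(s,y)\sim p(\boldsymbol\omega,a)$ and to $(s,\tilde y)\sim p(\boldsymbol\omega,b)$. Let $\kappa_H$ be the law of $(s,y,\tilde y)$. This tuple is consistent at $(\boldsymbol\omega,a,b)$, because $(s,y)$ and $(s,\tilde y)$ are consistent and $y|_U=\tilde y|_U$. It remains to arrange property (a).

**Step 3: a limit over extensions.**

An *extension* of $H$ is a morphism $\pi:H'\to H$ from a marked source that sends each mark to the corresponding mark. If $\sigma:H''\to H'$ is also an extension, say that $\pi\sigma$ lies *above* $\pi$.

Any two extensions lie below a third, namely their fibre product over $H$, marked by the pairs of corresponding marks. So the extensions, up to isomorphism, form a directed set. Define
$$p(\boldsymbol\omega,a,b)=\lim_{\pi:H'\to H}\ \pi\,\kappa_{H'} . \tag{4}$$

To see that the limit exists, fix a tuple $(s,y,\tilde y)$ of tables on $\Omega$. For an extension $\pi:H'\to H$, let $Z'$ be the variable $Z$ of $H'$, and put
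$$\alpha_\pi=\Pr_{p(\boldsymbol\omega',a')}\bigl[\pi(s',y')=(s,y)\mid Z'\bigr],\qquad
\beta_\pi=\Pr_{p(\boldsymbol\omega',b')}\bigl[\pi(s',y')=(s,\tilde y)\mid Z'\bigr].$$
Both are functions of $Z'$, whose law is the same in the two cases by Step 1. Since $Z'$ determines $s'$, conditional independence gives
$$(\pi\kappa_{H'})(s,y,\tilde y)=\mathbb E[\alpha_\pi\beta_\pi]=\tfrac14\,\mathbb E(\alpha_\pi+\beta_\pi)^2-\tfrac14\,\mathbb E(\alpha_\pi-\beta_\pi)^2. \tag{5}$$

Let $\sigma:H''\to H'$ be a further extension. If $u\in U'$, then $u\circ\sigma\in U''$. So $\sigma$ expresses $Z'$ as a function of $Z''$, and it is the same function for $a$ as for $b$. By (a) at length $t+1$,
$$\alpha_\pi=\mathbb E[\alpha_{\pi\sigma}\mid Z'],\qquad \beta_\pi=\mathbb E[\beta_{\pi\sigma}\mid Z'].$$
By Jensen's inequality, both second moments in (5) are nondecreasing along the directed set. They are bounded by 4, so both converge. Thus the limit (4) exists.

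Each $\pi\kappa_{H'}$ is a distribution on the finite set of consistent tuples $(s,y,\tilde y)$. By (a) at length $t+1$, it gives $(s,y)$ the law $p(\boldsymbol\omega,a)$ and $(s,\tilde y)$ the law $p(\boldsymbol\omega,b)$. The limit inherits these properties, so (b) holds at length $t+2$.

Finally, let $\tau:H_1\to H$ be an extension. The map $\pi\mapsto\tau\pi$, from extensions of $H_1$ to extensions of $H$, preserves the order and is cofinal by directedness. So applying $\tau$ to the limit (4) for $H_1$ gives the limit (4) for $H$. This is (a) at length $t+2$. $\square$

### 3.4 Conclusion

List the points of the original source as $\Omega_0=\{\omega_1,\dots,\omega_N\}$, and draw $(y_1,\dots,y_N)\sim p(\omega_1,\dots,\omega_N)$. Let player $i$ answer $y_l(q_i)$ to the question $q_i(\omega_l)$. By consistency, this is a well-defined strategy for a single copy of the game.

By (b), each $y_l$ has law $p(\omega_l)$. By (3), the expected winning probability of this random strategy is therefore
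$$\lim_n\ \Pr_{X\sim\mu_0^n,\ J}\bigl[\,f_n\text{ wins coordinate }J\ \big|\ X\in W_n\bigr]\ \ge\ v+\delta .$$
This contradicts the definition of $v$ and proves Theorem 2. $\blacksquare$
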